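# Explicit hypergraphs beyond the square-root barrier for the second eigenvalue

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1989 Friedman and Wigderson defined the second eigenvalue of a $k$-uniform hypergraph and asked for explicit hypergraphs in which it is as small as in random ones. For dense hypergraphs on $n$ vertices, $\lambda_1\asymp n^{k/2}$, and random hypergraphs have $\lambda_2\asymp n^{1/2}$. Explicit constructions have stopped at $\lambda_2\approx\sqrt{\lambda_1}\approx n^{k/4}$, which is the limit of flattening, Cauchy–Schwarz and trace arguments.

We give deterministic polynomial-time constructions with $\lambda_2\le n^{(1/4-c)k}$ for every $k\ge3$, and with $\lambda_2\le n^{o(k)}$ as $k\to\infty$. In the second case the exponent of the ratio $\lambda_1/\lambda_2$ is asymptotically optimal. The main step constructs $m$ signed permutation matrices of size $\mathrm{poly}(m)$ such that $\|\sum_x a_xU_x\|\le m^\varepsilon\|a\|_2$ for all $a$.

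## 1. Introduction

The *spectral norm* of a tensor $T:[n_1]\times\dots\times[n_k]\to\mathbb C$ is
$$\|T\|=\max\Big|\sum_x T(x_1,\dots,x_k)\,a_1(x_1)\cdots a_k(x_k)\Big|,$$
where the maximum is over unit vectors $a_i\in\mathbb C^{n_i}$. Upper bounds on this norm also hold for its real version.

As in [6, 7, 8], a *$k$-graph* $H$ on $[n]$ is a family of $k$-element multisets, so loops are allowed. Let $\tau_H$ be its symmetric $0/1$ adjacency tensor, $\rho(H)$ the mean entry of $\tau_H$, and $J$ the all-ones tensor. The Friedman–Wigderson eigenvalues are
$$\lambda_1(H)=\|\tau_H\|\ge\rho(H)\,n^{k/2},\qquad \lambda_2(H)=\|\tau_H-\rho(H)J\|.$$
(Lenz and Mubayi write $k!|E(H)|/n^k$ for the density. Because of loops this differs from $\rho(H)$ by $O(1/n)$, which is negligible at their precision but not at ours.) Testing on constant vectors shows that $\lambda_2(H)\le2\|\tau_H-\rho J\|$ for every real $\rho$.

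Lenz and Mubayi [7, 8] proved that, for dense $k$-graphs, $\lambda_2=o(\lambda_1)$ is equivalent to linear quasirandomness. We study the quantitative question that started the subject: how small can $\lambda_2$ be in an explicit hypergraph? Here *explicit* means computable deterministically in polynomial time. The polynomial may depend on the fixed parameters $k$ and $\varepsilon$.

### Previous results

Every $k$-graph of density $\rho$ has $\lambda_2\ge\sqrt{\rho(1-\rho)n}$, since some fibre of $\tau_H-\rho J$ has at least this Euclidean norm. Dense random $k$-graphs attain this order of magnitude. The random case is now well understood in sparse regimes too; see [6, 9, 14].

Explicit constructions are much weaker. Friedman and Wigderson [6] studied Cayley hypergraphs. Friedman [4] constructed essentially optimal ones on affine groups, with ordered edges, density $\rho\asymp n^{-1/2}$, and $\lambda_2=O(\sqrt\rho\,n^{k/4})$. At density $1/2$, products of Hadamard matrices give $n^{k/4+o(1)}$. Both bounds are essentially $\sqrt{\lambda_1}$. To our knowledge, no explicit construction has improved this exponent for any fixed $k\ge3$.

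There is a known reason for this (compare [15]). Let $T=\tau_H-\rho J$ with $\rho=\rho(H)$. Let $T\boxtimes T$ be the $k$-tensor of side $n^2$ with entries $T(x)T(x')$. Testing it on $n^{-1/2}\sum_v\delta_v\otimes\delta_v$ in every slot gives
$$\|T\boxtimes T\|\ge\rho(1-\rho)\,n^{k/2}.$$
Thus any general upper bound $B(\cdot)$ on the spectral norm that satisfies $B(T\boxtimes T)\le B(T)^2$ has
$$B(T)\ge\sqrt{\rho(1-\rho)}\;n^{k/4}\quad\text{for every hypergraph.}\tag{1}$$
This applies to norms of flattenings. It also applies to the iterated Cauchy–Schwarz and cycle-trace bounds of [7, 8]. We call (1) the *square-root barrier*.

### New results

**Theorem 1.** There are absolute constants $C,k_0$ with the following property. Fix $k\ge k_0$ and put $\varepsilon_k=C\log\log k/\log k$. For all sufficiently large $n$ and every rational $\rho\in(0,1)$, there is an explicit $k$-graph $H$ on $[n]$ with
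$$\|\tau_H-\rho J\|\le n^{\varepsilon_kk}.$$

The density may depend on $n$. At constant density, Theorem 1 gives $\lambda_2\le\lambda_1^{o(1)}$ as $k\to\infty$, in place of $\lambda_1^{1/2}$. The ratio $\lambda_1/\lambda_2$ is then at least $n^{k/2-o(k)}$, while the best possible ratio is of order $n^{(k-1)/2}$.

The barrier can be passed in every uniformity greater than two.

**Theorem 2.** There is an absolute constant $c>0$ such that, for every fixed $k\ge3$ and all sufficiently large $n$, there is an explicit $k$-graph $H$ on $[n]$ with
$$\|\tau_H-\tfrac12J\|\le n^{(1/4-c)k}.$$

Both theorems follow from a statement about matrices. Write $e_q(z)=e^{2\pi iz/q}$.

**Theorem 3.** For $0<\varepsilon\le1/2$ there is $C(\varepsilon)\le(1/\varepsilon)^{O(1/\varepsilon)}$ such that the following holds for all sufficiently large $m$ and all primes $q\le2m$. There are $N\le m^{C(\varepsilon)}$, explicit permutations $\pi_x$ of $[N]$, and explicit functions $\varphi_x:[N]\to\mathbb F_q$, for $x\in[m]$, such that the unitary matrices defined by
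$$U^\xi_x\,\delta_y=e_q(\xi\varphi_x(y))\,\delta_{\pi_x(y)}$$
satisfy
$$\Big\|\sum_{x=1}^m a_xU_x^\xi\Big\|\le m^\varepsilon\|a\|_2\qquad\text{for all }a\in\mathbb C^m,\ \xi\in\mathbb F_q\setminus\{0\}.$$

For $q=2$ these are signed permutation matrices. The trivial constant in this inequality is $m^{1/2}$, and the analogue of (1) is $m^{1/4}$. The essential point is that $N$ is polynomial in $m$. The explicit near-free permutations of O'Donnell and Wu [11] concern constant $m$.

Theorem 1 has two immediate consequences.

* **Mixing.** For all $S_1,\dots,S_k\subseteq[n]$, the number $e(S_1,\dots,S_k)$ of tuples in $S_1\times\dots\times S_k$ that form an edge satisfies
$$\Big|e(S_1,\dots,S_k)-\rho\prod_i|S_i|\Big|\le n^{\varepsilon_kk}\prod_i|S_i|^{1/2}.$$

* **Entanglement.** The geometric measure of entanglement of a tensor $T\in(\mathbb C^n)^{\otimes k}$ of Euclidean norm one is $-2\log_2\|T\|$. It is at most $(k-1)\log_2n$. Derksen and Makam [2, Problem 1.8] asked for explicit tensors of large entanglement, and constructed them for fixed $n$ and $k\to\infty$. For fixed $k$ and $n\to\infty$, the barrier (1) corresponds to $\frac k2\log_2n$. With $\rho=1/2$, our symmetric tensor $n^{-k/2}(2\tau_H-J)$ has entanglement at least $(1-2\varepsilon_k)k\log_2n-2$.

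### Method

We build the index $x$ in Theorem 3 one digit at a time. A new digit selects a perfect matching of a bipartite graph. On each edge we place the old matrices, multiplied by pseudorandom phases whose seed is the colour of the edge. For any given $a$, only a small set of colours fails to produce cancellation.

We therefore need a graph in which *every* small set of colours spans an extremely sparse subgraph. It is constructed in Section 3, using point–line incidences.

Several ingredients have earlier sources. Iterating an incidence theorem is modelled on the condensers of [1, 16]. The alternating coordinates in Section 3 resemble those of the Lazebnik–Ustimenko graphs [3]. Lemma 6 is Margulis's girth argument [10]. Treating typical and exceptional terms separately goes back to Kahn and Szemerédi [5].

## 2. An incidence lemma

We use the following bound. There is an absolute constant $C_0$ such that, for a prime $p$ and $1\le n\le p^2$, any family of at most $n$ points and at most $n$ lines in $\mathbb F_p^2$ has at most
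$$C_0\big(n^{22/15}+n^2/p\big)\tag{2}$$
incidences.

For $n\le c_0p^{15/11}$, with $c_0>0$ absolute, this is the theorem of Stevens and de Zeeuw [12, Theorem 3]. For larger $n$ it follows from Vinh's bound $n^2/p+p^{1/2}n$ [13], because then $p^{1/2}=O(n^{11/30})$.

For $u=(s,a,b)\in\mathbb F_p^3$, put
$$Q_u(X)=s+aX+bX^2+b^2X^3.$$

**Lemma 4.** Let $p>t$ be an odd prime, and let $Z_1,\dots,Z_t\subseteq\mathbb F_p$ have size at most $K$. Call $(u,j)\in\mathbb F_p^3\times[t]$ a *hit* if $Q_u(j)\in Z_j$. One can discard at most three hits for each $u$ so that, for every $(j,z)$, at most
$$K^*=C_0t^4\big(K^{29/15}+K^3/p\big)$$
of the remaining hits $(u,j)$ have $Q_u(j)=z$.

*Proof.* First fix distinct $j_1,\dots,j_4\in[t]$ and sets $A_1,\dots,A_4\subseteq\mathbb F_p$ of size at most $M$, where $1\le M\le p$. We claim that
$$\#\{u:Q_u(j_i)\in A_i\text{ for }1\le i\le4\}\le C_0\big(M^{44/15}+M^4/p\big).\tag{3}$$

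Put $z_i=Q_u(j_i)$. These four values determine $u$. Let $w_i=\prod_{l\ne i}(j_i-j_l)^{-1}$ and $\sigma=j_1+\dots+j_4$, and define
$$(\alpha,\beta)=\sum_{i=1,2}w_iz_i\,(j_i-\sigma,\,1),\qquad(\alpha',\beta')=\sum_{i=3,4}w_iz_i\,(j_i-\sigma,\,1).$$
The maps $(z_1,z_2)\mapsto(\alpha,\beta)$ and $(z_3,z_4)\mapsto(\alpha',\beta')$ are invertible, since the $j_i$ are distinct.

By Lagrange interpolation, the coefficients of $X^2$ and $X^3$ in $Q_u$ are $\alpha+\alpha'$ and $\beta+\beta'$. Hence $\beta+\beta'=(\alpha+\alpha')^2$. Equivalently, the point $(\alpha,\beta-\alpha^2)$ lies on the line
$$Y=2\alpha'X+\alpha'^2-\beta'.$$
The point determines $(z_1,z_2)$, and the line determines $(z_3,z_4)$. There are at most $M^2$ such points and at most $M^2$ such lines, so (2) gives (3).

Now regard each hit $(u,j)$ as an edge joining a node $u$ to a node $(j,Q_u(j))$. Let $I$ be a nonempty set of hits in which every $u$ that occurs has degree at least four. Let $M\le K$ be the largest number of nodes $(j,z)$ with a common $j$ that occur in $I$. Each hit of $I$ extends to four hits of $I$ with the same $u$. By (3),
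$$|I|\le C_0t^4\big(M^{44/15}+M^4/p\big).$$
At least $M$ nodes $(j,z)$ occur in $I$, so one of them has degree at most $K^*$.

Thus every nonempty set of hits contains either a node $u$ of degree between $1$ and $3$, or a node $(j,z)$ of degree between $1$ and $K^*$. In the first case, discard the hits at that node. In the second, keep them and set them aside. Repeat on the unprocessed hits. Each node is chosen at most once, which proves the lemma. ∎

## 3. A graph in which few colours span a sparse subgraph

Call a set of edges *$D$-sparse* if each edge can be assigned to one of its endpoints so that no vertex receives more than $D$ edges.

Let $L_1,R_1,\dots,L_t,R_t$ be permutations of a finite set $\Omega$. They define a bipartite multigraph on two copies of $\Omega$, with edge set $[t]\times\Omega$. The edge $(j,\omega)$ has *label* $j$, and joins the left vertex $L_j\omega$ to the right vertex $R_j\omega$. Every vertex meets exactly one edge of each label.

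**Proposition 5.** There are absolute positive integers $C_1,C_2$ with the following property. Let $0<\eta\le1/2$, let $t\ge2$, and let $p\ge t^{C_1/\eta}$ be prime. There are a set $\Omega$ with $|\Omega|\le p^{\eta^{-C_2}}$, permutations $L_j,R_j$ of $\Omega$ for $j\in[t]$, and a map $\mathrm{col}:\Omega\to\mathbb F_p$, all computable in time polynomial in $|\Omega|$, such that the following holds.

For all $Z_1,\dots,Z_t\subseteq\mathbb F_p$ of size at most $p^{1-\eta}$, the edge set
$$E_0=\{(j,\omega):\mathrm{col}(\omega)\in Z_j\}$$
is $D$-sparse, where $D=t^\eta+O(\log(1/\eta))$.

We start with a graph in which all very small edge sets are sparse. By Sanov's theorem, the matrices
$$A=\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad B=\begin{pmatrix}1&0\\2&1\end{pmatrix}$$
freely generate a free group. Hence so do the conjugates $g_j=B^jAB^{-j}$, $j\in[t]$. For a prime $P$, let $\Gamma$ be the bipartite graph on two copies of $\mathrm{SL}_2(\mathbb F_P)$ in which the edge $(j,v)$ joins $v$ to $g_jv$.

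**Lemma 6.** If $P\ge t^{64}$, every set of fewer than $P^{\eta/8}$ edges of $\Gamma$ is $\lceil t^\eta\rceil$-sparse.

*Proof.* As real matrices, the $g_j^{\pm1}$ have operator norm at most $27t^2\le t^7$. Let $\ell$ be the largest integer with $t^{7\ell}<P/2$. Then $t^{7\ell}\ge P/(2t^7)\ge P^{7/8}$. Distinct reduced words of length $\ell$ in the $g_j$ are distinct integer matrices whose entries have absolute value less than $P/2$. They therefore remain distinct modulo $P$.

Suppose a nonempty subgraph has minimum degree greater than $\lceil t^\eta\rceil$. From any of its vertices there are at least $t^{\eta\ell}\ge P^{\eta/8}$ non-backtracking walks of length $\ell$. They end at distinct vertices on the same side, so the subgraph has at least $P^{\eta/8}$ edges.

Every smaller nonempty edge set therefore has a vertex of degree between $1$ and $\lceil t^\eta\rceil$. Assign to that vertex its edges, remove them, and repeat. ∎

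*Proof of Proposition 5.* We construct a cover of $\Gamma$. We then apply Lemma 4 alternately on its two sides until so few edges remain that Lemma 6 applies.

**Parameters.** Put $\gamma=\eta/300$ and define
$$\theta_0=1-\eta,\qquad\mu_i=\min(\theta_i,1-\theta_i),\qquad\theta_{i+1}=\theta_i-\mu_i/60.$$
Let $r$ be the first index with $\theta_r\le\gamma$. While $\theta_i\ge1/2$, the quantity $1-\theta_i$ grows by a factor $61/60$ at each step. Afterwards $\theta_i$ shrinks by a factor $59/60$. Hence $3\le r=O(\log(1/\eta))$. Also $\mu_i\ge\gamma$ for $i<r$.

Choose $C_1$ large enough that the hypothesis on $p$ implies
$$p\ge t^{64},\qquad p^{\gamma/30}\ge4C_0t^4,\qquad p^\gamma\ge t.$$
Put $p_0=p$. By Bertrand's postulate, choose primes
$$p_{i+1}\in[p_i^2/2,\,p_i^2]\quad(0\le i<r),\qquad P\in\big[\tfrac12\sqrt{p_{r-1}},\,\sqrt{p_{r-1}}\big].$$
Then $(p/2)^{2^i}\le p_i\le p^{2^i}$, and so
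$$P\ge(p/4)^{2^{r-2}}\ge p^{2^{r-3}}\ge t^{64}.\tag{4}$$

Set $K_i=p_i^{\theta_i}$. For $i<r$, both $K_i^{29/15}$ and $K_i^3/p_i$ are at most $p_i^{2\theta_i-\mu_i/15}$. Therefore
$$C_0t^4\big(K_i^{29/15}+K_i^3/p_i\big)\le\tfrac12p_i^{2\theta_i-\mu_i/30}=\tfrac12(p_i^2)^{\theta_{i+1}}\le K_{i+1}.\tag{5}$$

**Construction.** Let $V_i=\mathbb F_{p_i}$ for $i<r$, and let $V_r=\mathrm{SL}_2(\mathbb F_P)$. For $1\le i\le r$ we have $|V_i|\le p_{i-1}^2$. Fix an injection $V_i\to V_{i-1}^2$, written $v\mapsto(a,b)$, and put
$$f_i(v,j)=aj+bj^2+b^2j^3\in V_{i-1}.$$

Let $\Omega=V_0\times\dots\times V_r$. Then $|\Omega|\le p^{2^{r+1}}\le p^{\eta^{-C_2}}$ for a suitable $C_2$. For $\omega=(v_0,\dots,v_r)$, let $\mathrm{col}(\omega)=v_0$. For an edge $(j,\omega)$, define
$$u_0=v_0,\qquad u_i=\big(v_{i-1}-f_i(v_i,j),\;v_i\big)\quad(1\le i\le r),\qquad u_{r+1}=g_jv_r.$$
The endpoints of this edge are
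$$L_j\omega=(u_0,u_2,u_4,\dots),\qquad R_j\omega=(u_1,u_3,u_5,\dots).$$

For fixed $j$ and $1\le i\le r$, the map $(v_{i-1},v_i)\mapsto u_i$ is a permutation of $V_{i-1}\times V_i$. It follows that $L_j$ and $R_j$ are permutations of $\Omega$.

Call the left side *side $i$* when $i$ is even, and the right side *side $i$* when $i$ is odd. For $1\le i\le r$, put $w_i=(u_{i-2},u_{i-4},\dots)$, which is empty when $i=1$. We need three facts.

* **(a)** The endpoint of an edge on side $i$ determines $u_i$ and $w_i$, without knowledge of $j$.
* **(b)** For fixed $j$, the tuples $w_i$ and $(v_0,\dots,v_{i-2})$ determine each other.
* **(c)** Regard $u_i$ as an element of $\mathbb F_{p_{i-1}}^3$ through the chosen injection. Then $v_{i-1}=Q_{u_i}(j)$.

**Removing sparse sets of edges.** We construct $E_0\supseteq E_1\supseteq\dots\supseteq E_r$ so that each $E_{i-1}\setminus E_i$ is $3$-sparse and the following holds.

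> $(\ast_i)$ Among the edges of $E_i$ with any given $j$ and $(v_0,\dots,v_{i-1})$, the coordinate $v_i$ takes at most $K_i$ values.

Property $(\ast_0)$ is the hypothesis $|Z_j|\le p^{1-\eta}$. Suppose $E_{i-1}$ has been constructed. For each possible value $w$ of $w_i$, let $Z_j^w$ be the set of values of $v_{i-1}$ on the edges of $E_{i-1}$ that have label $j$ and $w_i=w$. By (b) and $(\ast_{i-1})$, we have $|Z_j^w|\le K_{i-1}$.

For each $w$ separately, apply Lemma 4 over $\mathbb F_{p_{i-1}}$ to $Z_1^w,\dots,Z_t^w$. By (c), every edge of $E_{i-1}$ with $w_i=w$ gives a hit $(u_i,j)$ in this application. Obtain $E_i$ by deleting the edges whose hits are discarded.

By (a), all edges at a vertex on side $i$ share the same $w_i$ and $u_i$. They have distinct labels, so at most three of them are deleted. Thus $E_{i-1}\setminus E_i$ is $3$-sparse.

Now fix $j$ and $(v_0,\dots,v_{i-1})$. By (b) and (c), this fixes both $w_i$ and $Q_{u_i}(j)$. By Lemma 4 and (5), at most $K_i$ values of $u_i$ remain. Since $u_i$ determines $v_i$, property $(\ast_i)$ follows.

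**The remaining edges.** Properties $(\ast_0),\dots,(\ast_r)$ give $|E_r|\le tK_0\cdots K_r$. Since $\theta_i\le(60/59)^{r-i}\theta_r$,
$$\sum_{i=0}^r2^i\theta_i\le2^r\gamma\sum_{l\ge0}(30/59)^l\le3\gamma2^r.$$
Using $t\le p^\gamma$ and (4), we obtain
$$|E_r|\le p^{4\gamma2^r}\le P^{32\gamma}<P^{\eta/8}.$$

Project each edge $(j,\omega)$ to the edge $(j,v_r)$ of $\Gamma$. The endpoint on side $r$ determines $v_r$, and the other endpoint determines $g_jv_r$. So the projection is a graph homomorphism. It preserves labels, and is therefore injective on the edges at each vertex.

By Lemma 6, the image of $E_r$ is $\lceil t^\eta\rceil$-sparse. Pulling back the assignment of edges to endpoints shows that $E_r$ is too. Hence $E_0$ is $(3r+\lceil t^\eta\rceil)$-sparse.

The primes can be found by exhaustive search, and every map is given by a formula. This gives the claimed running time. ∎

## 4. Proof of Theorem 3

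We need a standard moment estimate.

**Lemma 7.** Let $U_x$ be unitary $N\times N$ matrices. Let $\zeta_x$ be $2\ell$-wise independent complex random variables of modulus one and mean zero. If $t\ge4\ell^2$, then for every coefficient vector $a$,
$$\Pr\Big[\Big\|\sum_xa_x\zeta_xU_x\Big\|>t\|a\|_2\Big]\le Nt^{-\ell}.$$

*Proof.* We may assume $\|a\|_2=1$. Let $X$ be the sum, and expand $\mathbb E\operatorname{tr}(XX^*)^\ell$ over sequences $x_1,\dots,x_{2\ell}$. A term vanishes if some index occurs exactly once. Every other term has absolute value at most $N\prod_i|a_{x_i}|$.

Group these terms by the partition of $[2\ell]$ that records which indices are equal. Each group contributes at most $N$, because $\sum_x|a_x|^b\le1$ for $b\ge2$. There are at most $(2\ell)^{2\ell}\le t^\ell$ partitions. So $\mathbb E\|X\|^{2\ell}\le Nt^\ell$, and Markov's inequality finishes the proof. ∎

Set
$$d=\lceil3/\varepsilon\rceil,\qquad t=\lceil m^{1/d}\rceil,\qquad\eta=\frac1{24d},$$
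and define integers
$$b_0=12C_1,\qquad b_{h+1}=b_h\big(1+12d\,\eta^{-C_2}\big).$$
Thus $b_d\le d^{O(d)}$. Take $m$ large enough that $t\ge16b_d^2$ and that Proposition 5 holds with $D=2t^\eta$.

Let $\mathbb K$ be the smallest extension of $\mathbb F_q$ with at least $t^d$ elements. Since $q\le2m$, we have $t^d\le|\mathbb K|\le t^{3d}$. Fix a nonzero $\mathbb F_q$-linear map $\psi:\mathbb K\to\mathbb F_q$.

For $h=0,\dots,d$ we construct permutations $\pi_x$ and functions $\varphi_x$, indexed by $x\in[t]^h$, on a set of size $N_h\le t^{b_h}$. They will satisfy
$$\Big\|\sum_{x\in[t]^h}a_xU_x^\xi\Big\|\le\Lambda_h\|a\|_2\quad\text{for all }a\text{ and all }\xi\ne0,\qquad\text{where }\Lambda_h=t^{3/2}(3\sqrt D)^h.\tag{6}$$
For $h=0$, take the single $1\times1$ matrix $1$. Suppose the construction is done for some $h<d$.

**Construction at level $h+1$.** Put $\ell=2b_h$, and let $\Sigma$ be the set of polynomials over $\mathbb K$ of degree less than $2\ell$. Then
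$$t^{2d\ell}\le|\Sigma|\le t^{6d\ell}.$$
Identify $[t]^h$ with a subset of $\mathbb K$. For uniformly random $s\in\Sigma$, the values $\psi(s(x))$ are uniform in $\mathbb F_q$ and $2\ell$-wise independent.

Choose a prime $p\in[|\Sigma|/2,|\Sigma|]$, and identify the set $\mathbb F_p$ with a subset of $\Sigma$. We have $p\ge t^{d\ell}\ge t^{C_1/\eta}$. Proposition 5 therefore supplies $\Omega$, the permutations $L_j,R_j$, and a colouring. Write $s_\omega\in\Sigma$ for the colour of $\omega$.

For $(j,x)\in[t]\times[t]^h$, define on $\Omega\times[N_h]$
$$\pi_{(j,x)}(L_j\omega,\,y)=(R_j\omega,\,\pi_x(y)),\qquad\varphi_{(j,x)}(L_j\omega,\,y)=\psi(s_\omega(x))+\varphi_x(y).$$
The new set has size $N_{h+1}=|\Omega|N_h\le t^{b_{h+1}}$.

**Exceptional colours.** Fix $\xi\ne0$ and a unit vector $(a_{j,x})$. Put
$$\alpha_j=\Big(\sum_x|a_{j,x}|^2\Big)^{1/2},\qquad X_{j,s}=\sum_xa_{j,x}\,e_q\big(\xi\psi(s(x))\big)\,U_x^\xi.$$
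Then $\sum_j\alpha_j^2=1$. The matrix we must bound is
$$M=\sum_{j,x}a_{j,x}U^\xi_{(j,x)}=\sum_{(j,\omega)}\delta_{R_j\omega}\delta_{L_j\omega}^{\mathsf T}\otimes X_{j,s_\omega}.$$

By (6) at level $h$, we have $\|X_{j,s}\|\le\Lambda_h\alpha_j$ for every $s$. By Lemma 7, the fraction of $s\in\Sigma$ with $\|X_{j,s}\|>t\alpha_j$ is at most
$$N_ht^{-\ell}\le t^{-\ell/2}\le|\Sigma|^{-2\eta}.$$
Let $Z_j\subseteq\mathbb F_p$ be the set of colours with this property. Since $p^\eta\ge2$,
$$|Z_j|\le(2p)^{1-2\eta}\le p^{1-\eta}.$$
Consequently $E_0=\{(j,\omega):s_\omega\in Z_j\}$ is $D$-sparse.

**The norm estimate.** Take unit vectors $f,g\in\mathbb C^\Omega\otimes\mathbb C^{N_h}$. Let $F(v)$ and $G(v)$ be the norms of their blocks at $v\in\Omega$. Then
$$|\langle g,Mf\rangle|\le\sum_{(j,\omega)}\|X_{j,s_\omega}\|\,F(L_j\omega)\,G(R_j\omega).$$

Each label class is a perfect matching. By Cauchy–Schwarz, the edges outside $E_0$ contribute at most $t\sum_j\alpha_j\le t^{3/2}$.

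Let $E_L\subseteq E_0$ be the set of edges assigned to their left endpoints. They contribute at most
$$\Lambda_h\Big(\sum_{(j,\omega)\in E_L}F(L_j\omega)^2\Big)^{1/2}\Big(\sum_{(j,\omega)}\alpha_j^2\,G(R_j\omega)^2\Big)^{1/2}\le\Lambda_h\sqrt D.$$
Indeed, the first sum counts each left vertex at most $D$ times, and the second sum equals one. The edges assigned to their right endpoints satisfy the same bound. Therefore
$$\|M\|\le t^{3/2}+2\sqrt D\,\Lambda_h\le\Lambda_{h+1},$$
which completes the induction.

Finally, for large $m$,
$$\Lambda_d=18^{d/2}\,t^{3/2+1/48}\le t^2\le m^{3/d}\le m^\varepsilon.$$
Keep any $m$ of the $t^d$ indices. The dimension satisfies $N_d\le m^{b_d}$, so we may take $C(\varepsilon)=b_d$. All fields, primes and sets used have size polynomial in $m$, so the construction is explicit. ∎

## 5. From matrices to hypergraphs

We use two standard facts.

* Multiplying a tensor entrywise by a unimodular function of one coordinate preserves its spectral norm.
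* The indicator of an interval in $\mathbb Z/M\mathbb Z$ is a linear combination of characters whose coefficients have absolute sum $O(\log M)$.

**Lemma 8.** Let $T$ be a tensor on $[n]^k$. Let $T^{\mathrm{sym}}(x)$ be the value of $T$ at the nondecreasing rearrangement of $x$. Then
$$\|T^{\mathrm{sym}}\|=O_k\big((\log n)^{k-1}\big)\,\|T\|.$$

*Proof.* Partition $[n]^k$ into $k!$ regions according to the sorting permutation, breaking ties by position. On each region, $T^{\mathrm{sym}}$ agrees with a coordinate permutation of $T$.

The indicator of a region is a product of $k-1$ functions of the form $1[x_a\le x_b]$ or $1[x_a<x_b]$. Each is the indicator of an interval in $\mathbb Z/2n\mathbb Z$, evaluated at $x_b-x_a$. By the two facts above, multiplying by it increases the norm by a factor $O(\log n)$. Summing over the regions proves the lemma. ∎

### Proof of Theorem 1

Apply Theorem 3 with $m=n>k$, a prime $q\in[n,2n]$, and a value of $\varepsilon$ chosen below. Given $x\in[n]^k$, define
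$$y_0=1,\qquad y_i=\pi_{x_i}(y_{i-1}),\qquad\Phi_i(x)=\varphi_{x_i}(y_{i-1})\qquad(1\le i\le k).$$
For a polynomial $f\in\mathbb F_q[X]$, put
$$T_f(x)=e_q\Big(\sum_{i=1}^kf(i)\Phi_i(x)\Big)=\mathbf 1^{\mathsf T}\,U_{x_k}^{f(k)}\cdots U_{x_1}^{f(1)}\,\delta_1.$$

Contracting $T_f$ with unit vectors $a_1,\dots,a_k$ replaces the $i$th matrix by $\sum_xa_i(x)U_x^{f(i)}$. This has norm at most $n^\varepsilon$ if $f(i)\ne0$, and at most $\sqrt n$ in every case. Let $z(f)$ be the number of zeros of $f$ in $\{1,\dots,k\}$. Then
$$\|T_f\|\le S\,n^{z(f)/2},\qquad\text{where }S=\sqrt N\,n^{\varepsilon k}.\tag{7}$$

For $0\le l<k$, let $Y_l(x)=\sum_i i^l\Phi_i(x)\in\mathbb F_q$, represented in $\{0,\dots,q-1\}$. Write
$$\rho'=\lfloor\rho q^k\rfloor q^{-k}=\sum_{w=0}^{k-1}c_wq^{-w-1},\qquad c_w\in\{0,\dots,q-1\}.$$
Let $F(x)$ be the indicator that $(Y_0,\dots,Y_{k-1})$ is lexicographically smaller than $(c_0,\dots,c_{k-1})$. Then $F=\sum_wF_w$, where
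$$F_w=1[\,Y_0=c_0,\ \dots,\ Y_{w-1}=c_{w-1},\ Y_w<c_w\,].$$

Fix $w$, and write $1[y<c_w]=\sum_\xi\beta_\xi e_q(\xi y)$, so that $\sum_\xi|\beta_\xi|=O(\log q)$. For $f=\sum_lf_lX^l$ of degree at most $w$, we have $\sum_lf_lY_l=\sum_if(i)\Phi_i$. Fourier expansion therefore gives
$$F_w-c_wq^{-w-1}J=\sum_{f\ne0,\ \deg f\le w}\gamma_fT_f,\qquad|\gamma_f|=q^{-w}|\beta_{f_w}|.$$

A nonzero $f$ in this sum has $z(f)\le w$. If the coefficient $f_w$ and a set of $z\le w$ zeros are prescribed, there are at most $q^{w-z}$ choices for $f$. By (7), and since $q\ge n$,
$$\big\|F_w-c_wq^{-w-1}J\big\|\le S\sum_\xi|\beta_\xi|\sum_{z=0}^w\binom kz q^{-z}n^{z/2}=O_k(S\log n).$$
Sum over $w$. Since $|\rho-\rho'|\,\|J\|\le1$, we get $\|F-\rho J\|=O_k(S\log n)$.

Let $\{x_1\le\dots\le x_k\}$ be an edge of $H$ exactly when $F(x_1,\dots,x_k)=1$. Then $\tau_H-\rho J=(F-\rho J)^{\mathrm{sym}}$. By Lemma 8, for large $n$,
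$$\|\tau_H-\rho J\|\le n^{\varepsilon k+C(\varepsilon)/2+1}.$$
Take $\varepsilon=A\log\log k/\log k$, with $A$ a sufficiently large absolute constant. For large $k$ we then have $\varepsilon\le1/2$ and $C(\varepsilon)\le\sqrt k$. The theorem follows. ∎

### Proof of Theorem 2

We first construct tensors with entries $\pm1$. For $h$ a power of two, let $W_h$ be the Sylvester–Hadamard matrix of order $h$. Its norm is $\sqrt h$.

To *attach* $W_h$ to slots $a,b$ of a tensor, replace their indices by $(x_a,u)$ and $(x_b,v)$, and multiply the entry by $W_h(u,v)$. This multiplies the spectral norm by at most $\sqrt h$. Indeed, after the other slots are contracted, the operation is the Kronecker product of a matrix with $W_h$. Note also that restricting index sets never increases the norm.

**Order three.** Apply Theorem 3 with $q=2$, $\varepsilon=1/8$, and $m$ a large power of two. Fix an integer $b\ge C(1/8)$ and put $M=m^b$. Taking a direct sum of copies of the matrices, we may assume $M\le N\le2M$. Define
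$$T(x,y,z)=(-1)^{\varphi_x(y)}\,W_{2M}(z,\pi_x(y)),\qquad x\in[m],\quad y,z\in[M].$$
Contracting the first slot with a unit vector $a$ gives a submatrix of $W_{2M}\sum_xa_xU_x^1$, where the sum is padded with zeros. Hence $\|T\|\le m^{1/8}\sqrt{2M}$.

Attach $W_{M/m}$ to slots $1,2$, and another copy to slots $1,3$. All three sides now have length $n_0=M^2/m=m^{2b-1}$. The norm is at most
$$m^{1/8}\sqrt{2M}\cdot\frac Mm=\sqrt2\,n_0^{3/4}m^{-1/8}=\sqrt2\,n_0^{3/4-\delta},\qquad\delta=\frac1{8(2b-1)}.$$
For general $n$, choose the least power of two $m$ with $n_0\ge n$, and restrict. This gives a sign tensor on $[n]^3$ of norm $O(n^{3/4-\delta})$.

**Orders two and four.** A restricted Hadamard matrix gives a sign tensor on $[n]^2$ of norm $O(n^{1/2})$.

For order four, choose a power of two $h$ with $n\le h^3<8n$. Take the order-three tensor of side $h^2$, and add a fourth slot of size one. Attach $W_h$ to each of the pairs $(1,4),(2,4),(3,4)$. Every side now has length $h^3$. After restriction we have a sign tensor on $[n]^4$ of norm $O(h^{3-2\delta})=O(n^{1-2\delta/3})$.

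**General order.** Split the $k$ slots into $\lfloor k/3\rfloor\ge k/5$ blocks of size three or four, and at most one block of size two. Let $T$ be the product of the corresponding tensors. They involve disjoint variables, so
$$\|T\|=O_k\big(n^{k/4-2\delta k/15}\big).$$
Define $H$ by $\tau_H=(J+T^{\mathrm{sym}})/2$. Lemma 8 proves the theorem with $c=\delta/8$. ∎

## 6. Remarks

**Loops.** Theorems 1 and 2 also hold for hypergraphs without loops, provided $J$ is replaced by the adjacency tensor of the complete loopless $k$-graph, as in [9]. Deleting loops multiplies the centred tensor by $\prod_{a<b}1[x_a\ne x_b]$. Each factor has Fourier coefficients of absolute sum at most two. The norm therefore grows by a factor of at most $2^{\binom k2}$, which the proofs absorb.

**What remains open.** We have not reached the random-like bound $\lambda_2=n^{1/2+o(1)}$ for any fixed $k\ge3$, so the strongest form of the Friedman–Wigderson problem remains open. The constant $c$ in Theorem 2 is very small. Our results concern the partition $\pi=1+\dots+1$, and it would be interesting to extend them to the eigenvalues $\lambda_{2,\pi}$ of [7, 8] for other partitions with at least three parts.
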